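\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\Pic{\operatorname{Pic}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\td{\operatorname{td}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\title{Linear series on covers of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an existence and connectedness theorem for Brill--Noether loci on every primitive simply branched cover of any curve of positive genus. For a general cover whose genus exceeds a bound linear in its degree, we deduce existence and irreducibility theorems for linear series of every rank.
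\end{abstract}

\maketitle

\section{Introduction}

For a general cover of $\PP^1$, the dimensions of the Brill--Noether loci were found in \cite{Pf,JR,La,CJ} and their irreducible components in \cite{LLV}; see \cite{Vo} for a survey. Over a base of positive genus, Knutsen and Lelli-Chiesa \cite{KL} determined the existence and the dimension of the families of pencils on a general cover of an elliptic curve. We extend their theorem to all base curves and all ranks, and prove that the resulting families are \emph{irreducible}. The irreducibility comes from a connectedness theorem that requires neither a general cover nor a bound on the genus.

Let $B$ be an arbitrary smooth projective complex curve of genus $h\geq1$. A cover $\varphi:C\to B$ of degree $k\geq2$ is \emph{primitive} if it does not factor through a nontrivial \'etale cover of $B$. When $m:=2g-2-k(2h-2)$ is positive, as we always assume, the primitive simply branched covers of genus $g$ form a smooth irreducible space $\cH_{g,k}(B)$ of dimension $m$ \cite{GK}.

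We call a $g^r_d$ $(L,W)$ on $C$ \emph{spanning} if a general fiber of $\varphi$ spans $\PP^r$, that is, if $W\otimes\cO_B\to\varphi_*L$ is injective. This forces $r\leq k-1$. A pencil is spanning exactly when it is not composed with $\varphi$. The spanning series form an open subscheme $G^r_d(C)^{sp}\subset G^r_d(C)$. Set $\rho(g,r,d)=g-(r+1)(g-d+r)$.

\begin{thm}\label{thm:main}
Let $1\leq r\leq k-1$. Assume that $g\geq20(r+1)kh$, or that $r=1$ and $g\geq2k(h-1)$. For a general cover $\varphi:C\to B$ in $\cH_{g,k}(B)$:
\begin{itemize}
\item[(i)] $G^r_d(C)^{sp}$ is nonempty if and only if $\rho(g,r,d)\geq0$ and, in case $r=k-1$, also $d\geq m/2$;
\item[(ii)] it is a normal local complete intersection of pure dimension $\rho(g,r,d)$, smooth if $r=1$, and smooth outside a subset of codimension at least $2+\frac13(g-20(r+1)kh)$ otherwise;
\item[(iii)] it is irreducible if it is nonempty and $\rho(g,r,d)>0$.
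\end{itemize}
\end{thm}

For $h=r=1$ the hypothesis on $g$ is vacuous. By (ii), base point free pencils are dense in $G^1_d(C)^{sp}$, so its closure is the variety $G^1_d(C)^{nc}$ of \cite{KL}. Thus Theorem \ref{thm:main} contains \cite[Thm.~1]{KL}, whose dimension statement is due to Kemeny \cite{Ke}. (For $k=2$ and $g\leq3$, the condition $\rho\geq0$ has to be added in \cite{KL}.) Pencils on double and triple covers of irrational curves were constructed in \cite{Fu,KKO,Sh}, and the direct image of a general bundle under a general cover was studied in \cite{CLV}.

To state the connectedness theorem, let $\cB_k$ be the stack of rank $k$ bundles on $B$ of Euler characteristic $d-g+1$, rigidified by removing scalar automorphisms. Direct image defines a morphism $\Pic^d(C)\to\cB_k$. For a representable morphism $Y\to\cB_k$, $y\mapsto V_y$, put
\[Y(C)=Y\times_{\cB_k}\Pic^d(C).\]
Let $c(Y)$ be the codimension in $\cB_k$ of the locus of bundles $V_y\otimes A$, with $y\in Y$ and $A\in\Pic^0(B)$. For instance, $Y$ may be the closure of one bundle or of a Harder--Narasimhan stratum, or the normalization of such a closure.

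\begin{thm}\label{thm:conn}
Let $\varphi:C\to B$ be any member of $\cH_{g,k}(B)$, or more generally any ramified cover with doubly transitive monodromy. Let $Y$ be irreducible and proper over $\cB_k$. Then $Y(C)$ is nonempty if $c(Y)\leq g-h$, and connected if $c(Y)<g-h$.
\end{thm}

This is an analogue of the classical existence theorem and of the connectedness theorem of Fulton and Lazarsfeld \cite{FL}, but $Y$ need not be a degeneracy locus.

The remaining linear series on a general cover are governed by the following consequence. Let an irreducible variety $Z$ parametrize a family of bundles $U_z$ on $B$ of rank $s\leq k$ and degree $e$. Let $G_d(C,Z)$ be the scheme of triples $(z,L,[\iota])$, where $L\in\Pic^d(C)$ and $\iota:U_z\to\varphi_*L$ is an injection, taken up to scalars. Let $c_Z\leq\infty$ be the codimension in $\cB_k$ of the locus of bundles containing some $U_z\otimes A$, $A\in\Pic^0(B)$, as a subsheaf.

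\begin{corollary}\label{cor:fam}
Fix $d$ and $Z$, assume $g\geq20skh$, and let $\varphi\in\cH_{g,k}(B)$ be general. Then $G_d(C,Z)$ is nonempty if and only if $c_Z\leq g-h$. It has pure dimension
\[\dim Z+g-1+s(d-g+1)-ke,\]
it is normal if $Z$ is, and it is irreducible if $c_Z<g-h$.
\end{corollary}

The spans of the fibers of $\varphi$ under an arbitrary $g^r_d$ define, up to projectivities, a nondegenerate map from $B$ to a Grassmannian $\mathbb G(s-1,r)$, of some degree $e$. For an irreducible component $Z$ of the space of such maps, let $G^r_{d,Z}(C)$ be the locus of series whose map lies in $Z$. These loci cover $G^r_d(C)$. We equip $Z$ with the pullbacks of the universal rank $s$ quotient.

\begin{corollary}\label{cor:all}
\begin{itemize}
\item[(i)] If $g\geq20kh\min\{r+1,k\}$ and $\varphi$ is general, then $G^r_{d,Z}(C)$ is nonempty if and only if $c_Z\leq g-h$. It has pure dimension $\dim Z+g-(r+1)^2-s(g-1-d)-ke$, and is irreducible if $c_Z<g-h$.
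\item[(ii)] Let $V$ be any rank $k$ bundle on $B$ and $u=h^1(\End V)$. If $g\geq20k^2h$ and $\varphi$ is general, then $\{L:\varphi_*L\simeq V\}$ is nonempty if and only if $u\leq g$. It is normal of dimension $g-u$, and irreducible if $u<g$.
\end{itemize}
\end{corollary}

The hypothesis on $g$ in Corollary \ref{cor:fam} cannot be removed. Examples at the end of the paper show that one needs $g>(2k-1)(h-1)$ for $s=2$, and $g\geq\binom{k+1}2(h-1)$ for $s=k$. For $h\geq2$ our bound is therefore optimal in these two cases, up to an absolute constant. We do not know whether Theorem \ref{thm:main} holds for all $g$, nor whether $G^r_d(C)^{sp}$ is everywhere smooth for $r\geq2$.

Theorem \ref{thm:conn} is proved by gluing pairs of points in fibers of $\varphi$, using spectral curves \cite{BNR} and a theorem of Totaro on disjoint divisors \cite{To}. For the dimension estimate we attach to a small cover the chain of elliptic curves with $k$-torsion nodes used in \cite{La,LLV}. Along it we follow orders of vanishing as Eisenbud and Harris do in \cite{EH}, together with a second order condition in the spirit of Arbarello and Cornalba \cite{AC}.

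\section{Proofs of the theorems}

A cover in $\cH_{g,k}(B)$ has monodromy group $S_k$. Indeed, the local monodromies generate a normal subgroup whose orbits define an intermediate \'etale cover. This subgroup is therefore transitive, and it is generated by transpositions.

We begin with Theorem \ref{thm:conn}. Let $\Gamma$ be the normalization of the closure of the complement of the diagonal in $C\times_BC$. It is irreducible, and it contains a point $(x_0,x_0)$ because $\varphi$ is ramified. Let $P\subset\Pic^0(C)$ be the kernel of the norm, an abelian variety of dimension $g-h$.

Let $\cB_\Lambda\subset\cB_k$ be the substack of bundles with a fixed determinant $\Lambda$. We make three reductions. First, normalize $Y$. Second, replace $Y$ by a connected component of its \'etale cover $\{(y,A):\det(V_y\otimes A)\simeq\Lambda\}$, mapped to $\cB_\Lambda$ by $V_y\otimes A$. These two steps replace $Y(C)$ by a finite surjective cover. Third, pass to the Stein factorization, which replaces $Y(C)$ by its image under a proper map with connected fibers. So we may assume that $Y$ is normal and finite over $\cB_\Lambda$, with image of codimension $c=c(Y)$. Assume $n:=g-h-c\geq0$.

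Choose very general points $(x_i,x_i')\in\Gamma$, lying over $b_i\in B$, and let $C_j$ be the nodal curve obtained by gluing $x_i$ to $x_i'$ for $i\leq j$. For a singular integral cover $C'$ we define $Y(C')$ using all torsion-free sheaves of rank one. Thus $Y(C)\subset Y(C_j)$.

Let $P_j$ parametrize a line bundle $N$ on $C$ and lines $H_i\subset N|_{x_i+x_i'}$, $i\leq j$, such that the sheaf $V\subset\varphi_*N$ of sections with values in the $H_i$ has determinant $\Lambda$. This is a $(\PP^1)^j$-bundle over a translate of $P$. Let $D_i,D_i'\subset P_j$ be the disjoint divisors where the sections of $V$ vanish at $x_i$, respectively $x_i'$. Gluing $D_i$ to $D_i'$ for all $i$ gives the space of torsion-free sheaves of rank one on $C_j$ with direct image in $\cB_\Lambda$ \cite{AK}. Each of $D_j,D_j'$ is a copy of $P_{j-1}$, so $P_j$ contains $2^j$ copies of $P_0$, which we call its \emph{vertices}.

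The scheme $Y_j=Y\times_{\cB_\Lambda}P_j$ is finite over $P_j$, and $Y_0=Y(C)$. Recall that the zero set of $l$ functions on a normal germ of dimension $l+a$ has all components of dimension $\geq a$, and cannot be disconnected by removing a subset of dimension $<a-1$ \cite[XIII, Thm.~2.1]{SGA}. We apply this in a smooth chart of $\cB_\Lambda$, where $Y_j$ is the preimage of the diagonal. It gives:
\begin{equation}\label{eq:local}
\parbox{0.85\textwidth}{every component of $Y_j$ has dimension $\geq n+j$, and two components that meet are joined by a chain of components whose consecutive intersections have dimension $\geq n+j-1$.}
\end{equation}

\begin{lemma}\label{lem:boundary}
Let $j\geq1$ and let $X$ be an irreducible variety, finite over $P_j$.
\begin{itemize}
\item[(i)] If $\dim X\geq j$, then $X$ meets $D_j\cup D_j'$. It meets both divisors unless it lies in one of them.
\item[(ii)] If $\dim X>j$, then each of $X\cap D_j$, $X\cap D_j'$ is connected or empty.
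\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be a Poincar\'e bundle. Up to sign, $D_j-D_j'$ is the pullback of the numerically trivial bundle $\lambda=\mathcal N_{x_j}\otimes\mathcal N_{x_j'}^{-1}$. For a nonzero abelian subvariety $A\subset P$, consider $f:C\to\Pic(A)$, $x\mapsto\mathcal N_x|_A$. If $f(x)-f(x')$ were constant on $\Gamma$, it would be zero, as it is at $(x_0,x_0)$. The induced homomorphism $\Pic^0(C)\to\Pic^0(A)$ would then factor through the norm, whereas it restricts to an isogeny on $A$. There are countably many $A$, so $\lambda$ has infinite order on each of them. Hence its pullback to any complete curve mapping nonconstantly to a translate of $P$ is nontrivial.

In (i), either $X$ contains such a curve or it maps onto a fiber $(\PP^1)^j$. In both cases it meets $D_j\cup D_j'$. The second assertion follows from $D_j\equiv D_j'$.

If (ii) fails, the pullback of $D_j+D_j'$ to a desingularization of $X$ has at least three connected components. Each has numerically trivial normal bundle, so their classes are proportional by the Hodge index theorem. By \cite[Thm.~2.1]{To}, three or more disjoint connected effective divisors with proportional classes on a smooth projective variety are multiples of fibers of a morphism to a curve. The image in $X$ of a general fiber contradicts (i).
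\end{proof}

\begin{lemma}\label{lem:retract}
If $n\geq1$, distinct connected components of $Y(C)$ lie in distinct connected components of $Y(C_j)$.
\end{lemma}

\begin{proof}
Let $X$ be a component of $Y_j$ not contained in $D_j\cup D_j'$. We claim that the nonempty connected sets $X\cap D_j$ and $X\cap D_j'$ lie in the same connected component of $Y_{j-1}$.

The definition of $P_j$ makes sense for all $(x_j,x_j')\in\Gamma$ not lying over $b_1,\dots,b_{j-1}$. This includes $(x_0,x_0)$, where the two embeddings of $P_{j-1}$ coincide. After a finite base change, $X$ is a general fiber of an irreducible family $\mathcal X$ over a smooth curve, with a fiber $X_0$ over $(x_0,x_0)$. It suffices to show that $X_0\cap D_j$ is connected. The horizontal part of the Cartier divisor cut on $\mathcal X$ by $D_j$ has connected fibers. So if $X_0\cap D_j$ is disconnected, this divisor has a connected component $\Delta\subset X_0$, and $\Delta|_\Delta\equiv0$. On a desingularized general complete intersection surface in $\mathcal X$, it induces a nonzero effective divisor of square zero inside a connected fiber. By Zariski's lemma its support is the whole fiber. This is impossible, since $\Delta$ misses the horizontal part. The claim follows.

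Thus every component $X$ of $Y_j$ determines one connected component of $Y_{j-1}$, the one containing $X\cap(D_j\cup D_j')$. By \eqref{eq:local} and Lemma \ref{lem:boundary}(i), components that meet determine the same one. By induction we get a locally constant map $Y_j\to\pi_0(Y(C))$ that is the obvious map on every vertex. Its restrictions to $D_i$ and $D_i'$ agree for each $i$, because every component of $Y_j\cap D_i$ meets a vertex, by Lemma \ref{lem:boundary}(i). It therefore descends to $Y(C_j)$.
\end{proof}

Let $F$ be torsion-free of rank one on an integral cover $C'$ of $B$, with direct image $V$. A \emph{Higgs field} is a section $\theta$ of $\End V\otimes\omega_B$. Away from the branch locus it is a matrix indexed by the sheets of $C'$. We call $F$ \emph{good} if $H^1(\cO_{C'})\to H^1(\End V)$ is surjective. Dually, no nonzero Higgs field has zero diagonal. In particular, goodness is preserved by direct image under a birational map of covers.

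\begin{lemma}\label{lem:good}
For $j\gg0$, every component of $Y_j$ contains good points.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, it suffices to show that the points of $P_j$ that are not good have codimension $>c$. Otherwise there is an irreducible projective family $T$ of pairs $(V,[\theta])$, with $\theta$ of zero diagonal, whose image in $P_j$ has codimension $\leq c\leq g-h$. If the image lies in $D_j$ or $D_j'$, we regard $T$ as a family over $P_{j-1}$, and the codimension drops by one. If not, Lemma \ref{lem:boundary}(i) gives a subfamily over $D_j=P_{j-1}$ with the same codimension.

In the second case an entry of $\theta$ vanishes on the subfamily. To see this, let $t$ be a parameter at $b_j$, and let $e_1,\dots,e_k$ be a frame of $\varphi_*N$ given by the sheets, with $e_1,e_2$ corresponding to $x_j,x_j'$. Near $D_j=\{v=0\}$, the bundle $V$ has the frame $te_1,\ e_2+ve_1,\ e_3,\dots,e_k$. In this frame the vanishing of the diagonal gives $t\theta_{11}+v\theta_{21}=0$. So $\theta_{21}(b_j)=0$ for $v\neq0$, hence on all of $T$. For $v=0$ this is the entry of $\theta$ at $(x_j',x_j)\in\Gamma$.

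Repeating the procedure, we obtain a point of $P_0$ and a nonzero Higgs field with zero diagonal that vanishes at $j-c$ or more general points of $\Gamma$. Such fields form a finite dimensional family, and each has finitely many zeros on the irreducible curve $\Gamma$. So $j$ is bounded.
\end{proof}

\begin{lemma}\label{lem:open}
In a family of integral covers with planar singularities, the good points of the schemes $Y(C')$ form a flat family with reduced fibers. Consequently, having a good point is an open condition on the base. So is the condition that two given sections lie in the same connected component of the good locus of a fiber.
\end{lemma}

\begin{proof}
The relative compactified Picard scheme $\overline\cP$ is flat with integral fibers \cite{AIK}. Let $\mathcal J$ be the relative generalized Jacobian. The map $(A,F)\mapsto(\varphi_*(A\otimes F),F)$ to $\cB_k\times\overline\cP$ is smooth at $(\cO,F)$ when $F$ is good. Pulling back to $Y$, we see that near a good point the fiber product of our family with $\mathcal J$ is smooth over $Y\times\overline\cP$. This proves the first two assertions. For the last, in a flat family with reduced fibers the union of the connected components of fibers that meet a section is open \cite[15.6.5]{EGA}.
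\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Fix $j$ as in Lemma \ref{lem:good}. Take an irreducible smooth chart of $Y$, which may be chosen to contain any two given points, and a line bundle $A$ on $C$ of very large degree. Let $S$ parametrize a point $y$ of the chart, an isomorphism $\det V_y\simeq\Lambda$ and an injection $\iota:V_y\to\varphi_*A$. It is irreducible.

Choose a very positive line bundle $M_0$ on $B$ and $\alpha_0\in H^0(C_j,\varphi^*M_0)$ mapping $C_j$ birationally onto its image in the total space of $M_0$. Put $M=M_0\otimes\det\varphi_*A\otimes\Lambda^{-1}$. Let $\Omega\subset H^0(C_j,\varphi^*M)$ be the open set of sections $\alpha$ mapping $C_j$ birationally onto a curve $C_\alpha$ in the total space of $M$. A point of $S$ gives $\alpha=\det(\iota)\alpha_0\in\Omega$. Since $\det(\iota)$ annihilates the cokernel of $\iota$, multiplication by $\alpha$ sends $\iota(V_y)$ into $\iota(V_y)\otimes M$. This makes $V_y$ a torsion-free sheaf of rank one on $C_\alpha$, and defines a tautological point of $Y(C_\alpha)$.

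For a general point of $S$ the tautological point is good. Indeed, the values of $\iota$ at many unramified points can be prescribed arbitrarily, and no nonzero Higgs field of $V_y$ has zero diagonal for general decompositions of sufficiently many fibers.

As $M$ is very positive, for general $\alpha\in\Omega$ the curve $C_\alpha$ is nodal, obtained from $C_j$ by gluing further pairs of points in fibers. We apply Lemma \ref{lem:open} first over $\Omega$, and then to the family obtained by moving the new pairs in $\Gamma$. It shows that $Y_{j'}\neq\emptyset$ for some $j'\geq j$. By \eqref{eq:local} and Lemma \ref{lem:boundary}(i), $Y_{j'}$ meets a vertex. Hence $Y(C)\neq\emptyset$.

Now let $n\geq1$ and take two points of $Y(C)$. By Lemma \ref{lem:good} they are connected within $Y(C_j)$ to good points $(y_1,F_1)$ and $(y_2,F_2)$. By direct image these define good points of every $Y(C_\alpha)$, hence two sections over $\Omega$ and over $S$. We may assume that the chart contains $y_i$ and that $F_i$ embeds in the direct image of $A$ on $C_j$. This embedding is a point of $S$ at which the tautological section equals the $i$-th section. By Lemma \ref{lem:open} and the irreducibility of $S$, over a general point of $S$ all three sections lie in one connected component of the good locus. Deforming as before, we find that $(y_1,F_1)$ and $(y_2,F_2)$ lie in one connected component of $Y(C_{j'})$. Lemma \ref{lem:retract} concludes the proof.
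\end{proof}

We turn to the local structure of these loci on a general cover. Let $\cH\supset\cH_{g,k}(B)$ be the smooth irreducible stack of all primitive covers by smooth curves of genus $g$, and let $\cP\to\cH$ be the universal $\Pic^d$. For $V=\varphi_*L$, duality gives $\End V\otimes\omega_B=\varphi_*L\otimes\varphi_*(\omega_C\otimes L^{-1})$. We accordingly write Higgs fields locally as $\theta=\sum\sigma_i\otimes\eta_i$.

An \emph{obstruction} is a nonzero Higgs field annihilating the image of $T_{(\varphi,L)}\cP\to H^1(\End V)$. It satisfies
\begin{align}
&\textstyle\sum\sigma_i\eta_i=0,\label{eq:one}\\
&\textstyle\sum(\sigma_i'\eta_i-\sigma_i\eta_i')=0\quad\text{at every simple ramification point.}\label{eq:two}
\end{align}
Equation \eqref{eq:one} is the vanishing of the diagonal and comes from varying $L$. Given \eqref{eq:one}, the left side of \eqref{eq:two} equals $2\sum\sigma_i'\eta_i$, and its vanishing is independent of trivializations. To obtain \eqref{eq:two}, deform $t=x^2$ to $t=x^2+\epsilon$. In the frame $\sigma_1=1$, $\sigma_2=x$, the resulting deformation of $V$ is given by the cocycle $\sigma_1\mapsto0$, $\sigma_2\mapsto-1/(2x)$. Its pairing with $\theta$ is the residue of $-\eta_2/(2x)$.

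Let $\cB_s$ be the rigidified stack of bundles of rank $s$ and degree $e$ on $B$. Obstructions of rank two are handled by deforming curves on a ruled surface, as is done on $E\times\PP^1$ in \cite{Ke,KL}.

\begin{lemma}\label{lem:two}
Let $Z\subset\cB_2$ be a closed substack with $\dim Z+g<m$. On a general cover, no obstruction has image in $U\otimes\omega_B$ for a subsheaf $U\subset V$ belonging to $Z$.
\end{lemma}

\begin{proof}
The map $\varphi^*U\to L$ defines $f:C\to\PP(U)$. It does not factor through $B$, so it is birational onto its image, the monodromy being $S_k$. Let $N'$ be the normal sheaf of $f$ modulo torsion. By \eqref{eq:one}, an obstruction with image in $U\otimes\omega_B$ gives a nonzero section $\eta$ of $f^*\Omega_{\PP(U)/B}\otimes\omega_C$. Locally, if $\sigma_1,\sigma_2$ is a frame of $U$ with $\sigma_2=v\sigma_1$ and $v$ regular, then $\eta=\sigma_1\eta_2\,dv$.

By \eqref{eq:two}, $\eta$ vanishes at the ramification points where $v'\neq0$. These points form the divisor of zeros of $f^*T_{\PP(U)/B}\to N'$. Hence $H^0(\omega_C\otimes N'^{-1})\neq0$ and $h^0(N')\leq g$. An irreducible family of distinct maps to a fixed surface, birational onto their images, has dimension at most $h^0(N')$, computed at its general member \cite{AC}, \cite[\S2]{CH}. So the covers in question form a family of dimension at most $\dim Z+g<m$.
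\end{proof}

For higher rank we assume $k\geq3$. All congruences below are modulo $k$. At a totally ramified point with local equation $t=x^k$, a rational Higgs field is a sum of monomials $x^a\otimes x^{\nu-a}dx$, where only the class of $a$ in $\ZZ/k$ matters. The least $\nu$ that occurs is the \emph{order} of the field. The corresponding coefficients form its \emph{leading vector} in $\CC^{\ZZ/k}$, which is well defined up to a scalar. The leading term is a monomial matrix, so a field of rank $\leq s$ has a leading vector with at most $s$ nonzero entries.

Let $E=\CC/(\ZZ+\tau\ZZ)$, $p=0$ and $q=1/k$, and let $t:E\to\PP^1$ have divisor $kp-kq$. We assume that its other two ramification points $x_\pm$ are distinct. This holds when $j(E)$ is transcendental, since covers with three branch points are defined over $\overline\QQ$. A line bundle $L$ of degree one on $E$ is \emph{special with center} $i\in\ZZ/k$ if $L\simeq\cO((i+1)p-iq)$.

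A \emph{solution of weight} $w$ is a rational Higgs field of $t_*L$, regular over $\CC^*$, that satisfies \eqref{eq:one} and \eqref{eq:two} and has order $\geq w-2$ at $p$ and $\geq-w$ at $q$. Its \emph{input} $(\gamma_a)$ is the vector of coefficients of $x^a\otimes x^{w-2-a}dx$ at $p$. Its \emph{output} $(\gamma_a')$ is the vector of coefficients of $x^{-a}\otimes x^{a-w}dx$ at $q$. By \eqref{eq:one}, both have sum zero.

\begin{lemma}\label{lem:ell}
\begin{itemize}
\item[(i)] A solution is determined by its input, and also by its output.
\item[(ii)] A nonzero vector is the input (or output) of a solution of weight $w$ for only finitely many $L$.
\item[(iii)] If $w\equiv1$, the output is proportional to the input. If moreover $L$ is special with center $i$, then $\gamma_i=\gamma_{i+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
The involution $x\mapsto q-x$ of $E$ exchanges inputs with outputs, and $w$ with $2-w$, so we only consider inputs in (i) and (ii). Multiplying by a power of $t$, assume $0\leq w<k$. Let $\vartheta$ be the odd Jacobi theta function, $\vartheta_a=\vartheta(a/k)$, and put
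\[z=\frac{\vartheta(x)}{\vartheta(x-q)},\qquad\psi=\frac{z'}z,\qquad
\phi_a=\frac{\vartheta'(0)\vartheta(a/k-x)}{\vartheta(x)\vartheta_a}=\frac1x-\zeta_a+Q_ax+\cdots.\]
Here $\zeta_a=\vartheta'(a/k)/\vartheta_a$, and $Q_a=\vartheta''(a/k)/(2\vartheta_a)$ up to a term independent of $a$. We may take $t=z^k$. The points $x_\pm$ are the zeros of $\psi$, and $x_++x_-=q$. We have
\begin{equation}\label{eq:polar}
\begin{aligned}
\phi_a\phi_b&=x^{-2}-(\zeta_a+\zeta_b)x^{-1}+\cdots,\\
\phi_a'\phi_b-\phi_a\phi_b'&=(\zeta_b-\zeta_a)x^{-2}+2(Q_a-Q_b)x^{-1}+\cdots.
\end{aligned}
\end{equation}

Suppose $L=\cO(v/k)$ is not special. Viewed as multivalued functions, the sections of $L$ and of $\omega_E\otimes L^{-1}$ on $E\setminus\{p,q\}$ have the bases $z^a\phi_{a+v}$ and $z^a\phi_{a-v}$, $a\in\ZZ$. The bounds on the orders give
\[\theta=\sum_{a\in\ZZ/k}\gamma_a\,z^a\phi_{a+v}\otimes z^{w-a}\phi_{w-a-v}.\]

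Suppose $L$ is special. Changing the center only shifts the indices, so let $L=\cO(p)$. Both spaces now have the basis $f_a$, where $f_a=z^a\phi_a$ for $a\not\equiv0$ and $f_a=z^a\psi$ for $a\equiv0$. Note that $f_1=-\kappa$ is constant, with $\kappa=\vartheta'(0)/\vartheta_1$. The function $f_a$ has order $a-1$ at $p$. Its order at $q$ is $1-a$ if $a\equiv1$, is $-1-a$ if $a\equiv0$, and is $-a$ otherwise. At each point these orders are distinct, so every tensor $f_a\otimes f_b$ occurring in $\theta$ satisfies the two bounds. This leaves
\[\theta=\begin{cases}
\sum_{a\not\equiv0}\gamma_af_a\otimes f_{-a}+\alpha\,1\otimes1&(w=0),\\
\sum_a\gamma_af_a\otimes f_{1-a}+\alpha\,1\otimes1&(w=1),\\
\sum_{a\not\equiv0,w}\gamma_af_a\otimes f_{w-a}+\alpha_1f_w\otimes1+\alpha_2\,1\otimes f_w&(w\geq2).
\end{cases}\]

Let $w\neq1$, with $L$ special or not. Since $z'(x_\pm)=0$, we may drop the powers of $z$ in \eqref{eq:two}. The resulting function $R$ has multipliers $1$ and $e^{2\pi iw/k}$, and by \eqref{eq:polar} has at most a double pole, at $p$. It vanishes at $x_\pm$, and $x_++x_-\neq w/k$. By Abel's theorem $R=0$.

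Now \eqref{eq:one} determines $\alpha$ or $\alpha_1+\alpha_2$ in terms of $\gamma$, and the double pole of $R$ determines $\alpha_1-\alpha_2$. This proves (i). For nonspecial $L$, equations \eqref{eq:one} and \eqref{eq:polar}, together with $R=0$ when $w\neq1$, give
\[\textstyle\sum\gamma_a\zeta_{a+v}=0\quad(w\neq1),\qquad\sum(\gamma_a-\gamma_{a+1})\zeta_{a+v}=0\quad(w=1).\]
The left sides are elliptic functions of $v/k$ with at least one pole, which proves (ii).

Finally let $w=1$. We have $\phi_a(q)\phi_{1-a}(q)=\kappa^2$, which gives (iii) for nonspecial $L$. For $L=\cO(p)$, condition \eqref{eq:two} says that
\[\sum_{a\not\equiv0,1}\gamma_az(\phi_a'\phi_{1-a}-\phi_a\phi_{1-a}')-\kappa(\gamma_0-\gamma_1)\psi'\]
vanishes at $x_\pm$. The sum has at most simple poles at $p$ and $q$. It is therefore a combination of $1$ and $\psi$, and takes the same value at $x_+$ and $x_-$. As $\psi'(x_+)=-\psi'(x_-)\neq0$, we get $\gamma_0=\gamma_1$. Since $\psi\sim-\kappa z$ at $q$, the output is $\kappa^2\gamma$ with the entries $0$ and $1$ exchanged, and (iii) follows.
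\end{proof}

\begin{lemma}\label{lem:sym}
Let $w\not\equiv1$ and let $L$ be special with center $i$. Let $\cK,\cK'\subset\CC^{\ZZ/k}$ be nonzero subspaces. Suppose that, for general $\tau$, every vector of $\cK$ is an input and the corresponding outputs form $\cK'$. Then all vectors of $\cK$ and $\cK'$ are invariant under $a\mapsto w+2i-a$, and some vector of $\cK'$ has no nonzero period.
\end{lemma}

\begin{proof}
We may take $i=0$. With $\mathsf q=e^{2\pi\sqrt{-1}\tau}$, the product formula gives, up to a function of $\tau$ alone,
\[\log\vartheta(x)=\log\sin\pi x-2\sum_{l\geq1}\frac{\mathsf q^l\cos2\pi lx}{l(1-\mathsf q^l)}.\]
Consider $\lambda\in\CC^{\ZZ/k}$ with $\lambda_0=\sum\lambda_a=0$. By this expansion, $\lambda$ is odd if $\sum\lambda_a\log\vartheta_a$ is independent of $\tau$, and $\lambda$ is even if $\sum\lambda_a\zeta_a$ vanishes identically.

For $\gamma\in\cK$ put $\lambda_a=\gamma_a-\gamma_{w-a}$. If $w\equiv0$, the identity $R=0$ gives $\sum\lambda_a\zeta_a=0$, whence $\lambda=0$. Otherwise it gives $\sum\lambda_aQ_a=0$. By the heat equation $\lambda$ is then odd, and so has period $w$. Symmetrically, the antisymmetric part of a vector of $\cK'$ is zero if $w\equiv2$, and has period $w-2$ otherwise.

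Call $a$ \emph{ordinary} if $a\not\equiv0,1,w-1,w$. Inputs vanish at $0$ and $w$, and outputs vanish at $1$ and $w-1$. On ordinary entries, the isomorphism $T_\tau:\cK\to\cK'$ from inputs to outputs is multiplication by
\[\mu_a=\kappa^2\,\frac{\vartheta_{a-1}\vartheta_{w-a-1}}{\vartheta_a\vartheta_{w-a}}.\]
If $\{a,w-a\}\neq\{b,w-b\}$, then $\mu_a/\mu_b$ is not constant. Indeed, let $\beta=[a]+[w-a]-[b]-[w-b]$, where $[a]$ denotes a basis vector. Constancy would make $(\beta_{l+1}-\beta_l)_l$ odd, so that $\beta_l=\beta_{1-l}$. Then $\{a,w-a\}$ would be stable under $l\mapsto1-l$, which forces $w\equiv1$.

It follows that, for general $\tau,\tau'$, an eigenvector $\gamma\in\cK$ of $T_{\tau'}^{-1}T_\tau$ involves at most one pair $\{a,w-a\}$ of ordinary entries. So $\gamma$ is supported on $\{a,w-a,1,w-1\}$, and its output $\gamma'$ on $\{a,w-a,0,w\}$.

Transposing the two tensor factors preserves solutions, and acts on inputs and outputs by $a\mapsto w-a$. So the antisymmetric parts of $\cK$ and $\cK'$, if nonzero, again satisfy the hypothesis. They then contain vectors $\gamma,\gamma'$ as above, with the nonzero periods $w$ and $w-2$. These vectors take each nonzero value at most twice, so $w\equiv w-2\equiv k/2$. This contradicts $k\geq3$.

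Hence all vectors are symmetric. Having sum zero, $\gamma'$ is a nonzero multiple of $[0]+[w]-[a]-[w-a]$. The Fourier transform of this vector at a primitive $k$-th root of unity $\xi$ is $(1-\xi^a)(1-\xi^{w-a})\neq0$, so it has no nonzero period.
\end{proof}

We say that a space of Higgs fields has \emph{rank $\leq s$} if all their images lie in one subsheaf of rank $s$. Let $\Sigma_u\subset\cP$ be the closed locus where some obstruction lies in a $u$-dimensional space of Higgs fields of rank $\leq s$. Put $\varkappa=2+\frac13(g-20skh)$.

\begin{prop}\label{prop:key}
If $s\leq k$ and $g\geq20skh$, a general fiber of $\Sigma_u\to\cH$ is empty or has dimension at most $g-u-\varkappa$.
\end{prop}

\begin{proof}
For $s\leq2$ the fiber is empty, by Lemma \ref{lem:two} applied to $Z=\cB_2$, of dimension $4h-3$, in each degree. Let $s\geq3$, and suppose that a general fiber is nonempty of dimension $D$. By properness every fiber has dimension $\geq D$.

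\emph{The degeneration.} Let $C^0\to B$ be a cyclic cover ramified only at two points, both totally. It has genus $kh$. Let $q_0$ be one of these points, over $b\in B$. Attach at $q_0$ a chain of $\delta=g-kh$ curves $(E_j,p_j,q_j)$ as above, with $p_j$ glued to $q_{j-1}$ and with $j$-invariants algebraically independent over $\QQ$. This is an admissible cover of $B$ with a chain of lines attached at $b$. Smooth its nodes by $xx'=\epsilon_j$ over $\CC[[\epsilon_1,\dots,\epsilon_\delta]]$. Over the generic point of $S_j=\{\epsilon_{j+1}=\dots=\epsilon_\delta=0\}$, the first component is a smooth primitive cover $C^j\to B$, totally ramified at $q_j$.

The relative Picard scheme of line bundles of total degree $d$ and degree one on each $E_j$ is proper. Starting from the closure of $\Sigma_u$, we find irreducible closed subsets $\cT_\delta\supset\dots\supset\cT_0$ of it, with $\cT_j$ dominating $S_j$ and of relative dimension $\geq D$. Let $L^j$ be the line bundle on $C^j$ given by the generic point of $\cT_j$. Fix a closed point of $\cT_0$ that is generic over a countable field of definition, and let $L_j$ be its restriction to $E_j$. We call the \emph{step} $j$ special with center $i$ if $L_j$ is so.

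\emph{Counting Higgs fields.} For $\emptyset\neq I\subset\ZZ/k$, let $a_j^I$ be the largest dimension of a space of rank $\leq s$ of rational Higgs fields that are regular for all the bundles $\varphi_*L^j(iq_j)$, $i\in I$. Write $a_j=a_j^{\ZZ/k}$. A field that vanishes at $b$ for one of these bundles is regular for all of them, so
\[a_j\leq a_j^I\leq a_j+sk.\]
If the complement of $I$ consists of $l$ pairwise nonadjacent classes, then $a_j^I\leq a_j+l$, since each missing class imposes one linear condition.

We claim that $a_j^I\leq a_{j-1}^I$ unless step $j$ is special with center in $I$. For $i\in I$, extend $L^j(iq_j)$ over a valuation ring centered at the generic point of $\cT_{j-1}$, with degree zero on $E_j$. Its restriction to $E_j$ specializes to $L_j(iq_j-(i+1)p_j)\not\simeq\cO$, so it has no cohomology. By cohomology and base change, the direct image on $B$ specializes to $\varphi_*L^{j-1}(iq_{j-1})$. The claim follows by semicontinuity. Consequently:
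\begin{itemize}
\item[(a)] $a_j-a_{j-1}$ is at most $1$, and at most $0$ if step $j$ is not special;
\item[(b)] over three consecutive special steps whose centers satisfy $2i\equiv2i'\equiv2i''$, the increase of $a_j$ is at most $2$;
\item[(c)] over any interval of steps whose centers omit some class, the increase is at most $sk$.
\end{itemize}

The curve $C^0\times_BC^0$ is a union of graphs of automorphisms. On each of them a Higgs field is a section of a line bundle of degree $2kh-2$. So a nonzero field on $C^0$, regular away from $b$, has order at most $2kh-2$ at $q_0$. The fields counted by $a_0$ have order at least $k-1$. Those of a given order have leading vectors in a space of dimension $\leq s$, since no such vector has more than $s$ nonzero entries. Hence $a_0\leq s(2kh-k)$.

For an interval $J$ of steps, let $\td(J)$ be the transcendence degree of the points $L_j$, $j\in J$, over the field generated by the corresponding $j$-invariants. The \emph{cost} of $J$ is $\td(J)$ plus the increase of $a_j$ over $J$. A single step costs at most $1$ by (a). We have $u\leq a_\delta+sk$ and $D\leq kh+\sum\td(J)$. So for every partition of the steps into intervals,
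\begin{equation}\label{eq:cost}
D+u\leq kh+2skh+\sum\operatorname{cost}(J).
\end{equation}

\emph{The limit of an obstruction.} Take an arc in $\cT_\delta$ through the chosen point of $\cT_0$, with smooth generic curve. After a base change there is an obstruction $\theta$ of rank $\leq s$ over its generic point. Suitably rescaled, $\theta$ has a nonzero limit on each component of the chain. Each limit has rank $\leq s$, is regular away from the nodes, and satisfies \eqref{eq:one} and \eqref{eq:two}. Let $\nu_j$ be its order at $q_j$, and $\gamma^j$ its leading vector there, indexed as an output.

Expand $\theta$ at the node $xx'=\epsilon_j$, where $x$ is the parameter at $q_{j-1}$. Let $v_\nu$ be the least valuation of the coefficients of the monomials
\[x^a\otimes x^{\nu-a}dx=-\epsilon_j^{\nu+1}\,x'^{-a}\otimes x'^{a-\nu-2}dx',\qquad a\in\ZZ/k.\]
Then $\nu_{j-1}$ is the least $\nu$ minimizing $v_\nu$. The order at $p_j$ is $-\nu'-2$, where $\nu'$ is the largest $\nu$ minimizing $v_\nu+\nu\operatorname{val}(\epsilon_j)$. Thus $\nu'\leq\nu_{j-1}$, and if equality holds the two leading vectors agree.

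If $\nu_j\geq\nu_{j-1}$, the limit on $E_j$ is therefore a solution of weight $-\nu_{j-1}$. By Lemma \ref{lem:ell}(i), it follows that $\nu_j=\nu_{j-1}$ and that the input and output are $\gamma^{j-1}$ and $\gamma^j$. In particular
\[2kh-2\geq\nu_0\geq\nu_1\geq\dots\geq\nu_\delta\geq0.\]
There are fewer than $2kh$ steps at which the order drops. The other steps form fewer than $2kh$ maximal intervals, which we call \emph{runs}. The weight $w$ is constant on a run, and at most $2h$ runs have $w\equiv1$.

\emph{The cost of a run.} Let $J$ be a run of length $l$. Call $j\in J$ \emph{free} if the $j$-invariant of $E_j$ is transcendental over each of the fields $\overline\QQ([\gamma^{j-1}])$ and $\overline\QQ([\gamma^j])$. Let $n_-$ and $n_+$ count the steps failing the first and the second condition, respectively.

The first input of the run has sum zero and at most $s$ nonzero entries, so as a projective point it has transcendence degree $\leq s-2$. By Lemma \ref{lem:ell}(i) and (ii), all the $L_j$ and $[\gamma^j]$ in the run are algebraic over this point and the $l$ $j$-invariants. Computing transcendence degrees gives $l+\td(J)\leq s-2+l-n_-$. Starting instead from the last output gives $n_+\leq s-2$. Hence
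\begin{equation}\label{eq:td}
\td(J)\leq s-2,\qquad\td(J)+n_-+n_+\leq2s-4.
\end{equation}

Suppose $w\equiv1$. By Lemma \ref{lem:ell}(iii), $[\gamma^j]$ is the same throughout the run, and its entries $i$ and $i+1$ agree for every center $i$. Its entries are not all equal, so (c) applies. The cost is at most
\[\min\{l,sk\}+s-2\leq\tfrac23l+\tfrac13sk+s-2.\]

Suppose $w\not\equiv1$. Let $\cK_j$ be the smallest subspace defined over $\overline\QQ$ containing $\gamma^j$. For a fixed center, the relation between inputs and outputs is linear, and is defined over $\overline\QQ$ on the irreducible modular curve of triples $(E,p,q)$. So at a free special step, $\cK_{j-1}$ and $\cK_j$ satisfy the hypothesis of Lemma \ref{lem:sym}. If the steps $j$ and $j+1$ are both free and special, with centers $i$ and $i'$, then all vectors of $\cK_j$ have period $2(i-i')$. The lemma now gives $2i\equiv2i'$. By (a) and (b), the increase of $a_j$ over three consecutive free steps is at most $2$. Dividing the run into triples and using \eqref{eq:td}, we bound its cost by
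\[\tfrac13(2l+2)+2s-4=\tfrac23l+2s-\tfrac{10}3.\]

Adding up the runs and the steps at which the order drops, the total cost is at most $\frac23\delta+2kh(2s-3)+\frac23skh$. Now \eqref{eq:cost} yields
\[D+u\leq\tfrac23g+\tfrac{20}3skh-\tfrac{17}3kh\leq g-\varkappa.\qedhere\]
\end{proof}

Let $\cF$ be the rigidified stack of inclusions of sheaves $U\subset V$, with $U\in\cB_s$ and $V\in\cB_k$. It is a relative Quot scheme, hence proper, over $\cB_k$. Its fiber over $U\in\cB_s$ is open in the stack of extensions by $U$ of coherent sheaves of fixed rank and degree. So $\cF\to\cB_s$ is smooth with irreducible fibers. For $Z$ representable and of finite type over $\cB_s$, put
\[G_d(C,Z)=(Z\times_{\cB_s}\cF)(C),\]
which agrees with the definition in the introduction.

\begin{prop}\label{prop:flat}
Let $Z$ be integral. Assume that $g\geq20skh$, or that $g\geq2k(h-1)$ and $Z$ maps to the closure of $[\cO_B^{\oplus2}]$ in $\cB_2$. For a general cover, $G_d(C,Z)$ is empty or of pure dimension $\dim Z+g-1+\chi$, where $\chi=s(d-g+1)-ke$. It is normal if $Z$ is, and the preimage of a given dense open subset of $Z$ is dense in it. If $Z$ is smooth, it is a local complete intersection, smooth outside codimension $\varkappa$ in the first case and smooth in the second.
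\end{prop}

\begin{proof}
Consider $\cQ=\cF\times_{\cB_k}\cP\to\cB_s$. Over a chart of $\cB_s$, represent $R\Hom(U,V)$ by a map of vector bundles $E^0\to E^1$; their ranks differ by $\chi$. Then $\cQ$ is open in the zero scheme of the induced section of $E^1(1)$ on $\PP(E^0)$. Its expected relative dimension is $m+g-1+\chi$. It is smooth of this relative dimension wherever $T\cP\to\Ext^1(U,V)$ is surjective, that is, wherever $\Hom(V,U\otimes\omega_B)$ contains no obstruction.

In the first case, restrict to the open subset of $\cH$ given by Proposition \ref{prop:key}. In the fiber over $U$, the remaining points with $\dim\Ext^1(U,V)=u$ lie over $\Sigma_u$. They form a set of dimension at most
\[m+(g-u-\varkappa)+(\chi+u-1)=m+g-1+\chi-\varkappa.\]
So $\cQ\to\cB_s$ is flat, and its fibers are local complete intersections, smooth outside codimension $\varkappa\geq2$. In particular they are normal. The same count bounds the obstructed locus on each individual cover.

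In the second case, the closure of $[\cO_B^{\oplus2}]$ has dimension $-3$, and $g-3<m$. By Lemma \ref{lem:two}, after shrinking $\cH$ the map $\cQ\to\cB_s$ is smooth over this closure.

In both cases the assertions follow by pulling back to $Z$ and taking a general fiber over $\cH$.
\end{proof}

It remains to combine Theorem \ref{thm:conn} with Proposition \ref{prop:flat}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s=r+1$ and let $Z\subset\cB_s$ be the substack $[\cO_B^{\oplus s}]$, which is smooth of dimension $1-s^2$. Then $G^r_d(C)^{sp}=G_d(C,Z)$, and Proposition \ref{prop:flat} gives (ii). The conditions in (i) are necessary, by (ii) and because $\deg\varphi_*L=d-m/2$. Assume that they hold.

Let $\overline Z$ be the normalization of the closure of $Z$, and $Y=\overline Z\times_{\cB_s}\cF$. It is irreducible and proper over $\cB_k$. By Proposition \ref{prop:flat}, $Y(C)$ is normal and contains $G^r_d(C)^{sp}$ as a dense open subset. By Theorem \ref{thm:conn}, it suffices to prove $c(Y)\leq g-h$, with strict inequality when $\rho>0$.

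At a point $W\otimes\cO_B\subset V$, the differential of $Y\times\Pic^0(B)\to\cB_k$ has the same cokernel as
\[H^1(\cO_B)\to\Hom(W,H^1(V)).\]
The dimension of this cokernel bounds $c(Y)$. Put $l=g-d+r=s-\chi(V)$ and take $V=A_1\oplus\dots\oplus A_k$, a sum of line bundles with $A_1,\dots,A_s$ effective. If $l\leq0$, we can arrange $H^1(V)=0$, and so $c(Y)=0<g-h$. If $l>0$, we can arrange $h^0(V)=s$ and $h^1(A_1)=\min\{l,h\}$. For $s=k$ this uses $l\leq kh$, which is the condition $d\geq m/2$. As $H^1(\cO_B)\to H^1(A_1)$ is surjective, we get $c(Y)\leq sl-\min\{l,h\}$. This equals $g-h-\rho$ if $l\geq h$. If $l<h$ it is at most $r(h-1)<g-h$; for $r=1$ this uses $g\geq2h$, a consequence of $m>0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:fam} and \ref{cor:all}]
Dimension and normality in Corollary \ref{cor:fam} are given by Proposition \ref{prop:flat}, which also allows us to shrink $Z$. Assume $Z$ smooth, and let $\overline Z$ be the normalization of $\cB_s$ in $Z$. It is normal and finite over $\cB_s$. After shrinking again, $Z\to\overline Z$ is smooth with irreducible fibers over a dense open subset.

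Put $Y=\overline Z\times_{\cB_s}\cF$, so that $c(Y)=c_Z$. The scheme $Y(C)$ is normal, and $G_d(C,Z)$ is smooth with irreducible fibers over a dense open subset of it. Theorem \ref{thm:conn} gives existence and irreducibility. Conversely, make the second reduction in the proof of Theorem \ref{thm:conn}, and let $f$ be the general fiber dimension of $Y\to\cB_\Lambda$ over its image. If $Y(C)$ is nonempty, it has dimension $g-h-c_Z+f$, and its fibers over $\Pic^d(C)$ have dimension $\geq f$. So $c_Z\leq g-h$.

In Corollary \ref{cor:all}(i), $G_d(C,Z)$ is a principal $\mathrm{PGL}_{r+1}$-bundle over $G^r_{d,Z}(C)$. In (ii), take for $Z$ a point with the bundle $V$. Then $c_Z=u-h$, and $G_d(C,Z)$ is a principal $\operatorname{Aut}(V)/\CC^*$-bundle over the locus in question.
\end{proof}

We close with the two examples announced in the introduction. First let $Z$ be a point with the bundle $\cO_B\oplus\omega_B^{-1}$, and $d=0$. The dimension predicted by Corollary \ref{cor:fam} is $g-m-1$. But $h^0(\varphi^*\omega_B)\geq g-m$, and every section $\eta$ not coming from $B$ gives an injection $(1,\eta)$ into $\varphi_*\cO_C$. The prediction thus fails when $g-m>h$, that is, when $g\leq(2k-1)(h-1)$.

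Second, the direct image of a theta characteristic carries a nondegenerate quadratic form with values in $\omega_B$. Orthogonal bundles form a stack of dimension $\binom k2(h-1)$, so every family $Z$ of such bundles has $c_Z\geq\binom{k+1}2(h-1)-h$ for $d=g-1$. Every cover has theta characteristics, so for some such family $G_{g-1}(C,Z)$ is nonempty on a general cover. The existence criterion thus fails when $g<\binom{k+1}2(h-1)$.

\end{document}
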